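\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bk}{\mathbf k}
\newcommand{\Kb}{\overline K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\wh}{\widehat}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\renewcommand{\labelenumi}{(\theenumi)}

\title{Nilpotent and solvable Galois groups of backward orbits\\ in arbitrary dimension}
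\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a polarized endomorphism of a normal projective variety over a number field, and let $\alpha$ be a non-exceptional point. We prove that the Galois group of the backward orbit of $\alpha$ is virtually solvable of finite rank if and only if $f$ is an exceptional map with CM. It is virtually nilpotent if and only if, in addition, $\alpha$ is preperiodic. This strengthens the theorem of Ji, Song and Xie, who classified the virtually abelian case. In place of Frobenius elements, the proof uses derivations of the function field which come from wild ramification.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $K$ is a number field, $X$ is a geometrically integral normal projective variety of dimension $k$ over $K$, and $f:X\to X$ is $d$-polarized: $f^*L\simeq L^{\otimes d}$ with $L$ ample and $d\geq2$. The iterated preimages of a point $\alpha\in X(K)$ generate a Galois extension $K_\infty(f,\alpha)$ of $K$, and we put
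\[
G_\infty(f,\alpha):=\Gal(K_\infty(f,\alpha)/K).
\]
The point $\alpha$ is \emph{non-exceptional} if these preimages are Zariski dense. One then expects $G_\infty(f,\alpha)$ to be far from commutative, unless $f$ is built from algebraic groups. For polynomials in one variable, Andrews and Petsche \cite{AP20} conjectured a list of the abelian cases. The abelian problem is now well understood.
\begin{enumerate}
\item On $\mathbb P^1$, an abelian group forces $f$ to be postcritically finite, by Ferraguti, Ostafe and Zannier \cite{FOZ24}. It also forces $\alpha$ to be preperiodic, by Leung and Petsche \cite{LP25}.
\item Ferraguti and Pagano \cite{FP26} proved the conjecture, and determined the backward orbits on $\mathbb P^1$ with infinitely many abelian points.
\item Independently, Ji, Song and Xie \cite{JSX26} proved the conjecture and classified the virtually abelian cases in every dimension.
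\end{enumerate}
The last result is stated in the following terms.

\begin{definition}[\cite{JSX26}]\label{def_exc}
An \emph{AT-variety} is a torsor $Y\to A$ under a torus $T$ over an abelian variety $A$. A finite self-map $\psi$ of $Y$ is a \emph{$d$-lift} if it induces a $d$-polarized isogeny $\psi_A$ of $A$ and the $d$-th power map of $T$. The map $f$ is \emph{exceptional} if, over $\Kb$, there are an integer $l\geq1$, a $d^l$-lift $\psi:Y\to Y$, and a finite morphism $h$ from $Y$ onto a dense open set $X^\circ\subset X$, with $h\circ\psi=f^l\circ h$. It is \emph{exceptional with CM} if $A$ can be taken to be a point or to have complex multiplication.
\end{definition}

\begin{theorem}[{\cite[Theorem 1.6]{JSX26}}]\label{thm_JSX}
Let $\alpha\in X(K)$ be non-exceptional. Then $G_\infty(f,\alpha)$ is virtually abelian exactly when $f$ is exceptional with CM and $\alpha$ is preperiodic.
\end{theorem}

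The proofs in \cite{FP26,JSX26} need a single Galois automorphism which satisfies a congruence at all places above a given prime. This is where commutativity enters. In a nilpotent group of class two, a Frobenius element can already have infinitely many conjugates.

\subsection{Main results}

A profinite group has \emph{finite rank} if its closed subgroups are topologically generated by a bounded number of elements. Compact $p$-adic Lie groups have finite rank, and so do finite products of them.

\begin{theorem}\label{thm_main}
Let $\alpha\in X(K)$ be non-exceptional.
\begin{enumerate}
\item The group $G_\infty(f,\alpha)$ is virtually solvable of finite rank if and only if $f$ is exceptional with CM.
\item The group $G_\infty(f,\alpha)$ is virtually nilpotent if and only if $f$ is exceptional with CM and $\alpha$ is preperiodic. In that case it is virtually abelian.
\end{enumerate}
\end{theorem}

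Part (2) replaces ``abelian'' by ``nilpotent'' in Theorem \ref{thm_JSX}, with no further hypothesis. Part (1) separates the two conditions of that theorem: the exceptional maps with CM are recognized from the Galois group of any one non-exceptional point. For instance, $f(z)=z^d$ and $\alpha=2$ fall under (1) but not under (2).

A positive proportion of the backward orbit is enough to force exceptionality.

\begin{theorem}\label{thm_density}
Let $M/K$ be a Galois extension whose group is virtually nilpotent, or virtually solvable of finite rank. If $f$ is not exceptional with CM, then for every $\alpha\in X(K)$,
\[
\#\bigl(f^{-n}(\alpha)\cap X(M)\bigr)=o(d^{kn})\qquad(n\to\infty).
\]
\end{theorem}

For example, $M$ may be the compositum of all nilpotent extensions of $K$ of class at most $c$, or any solvable $p$-adic Lie extension.

\begin{remark}
We expect Theorem \ref{thm_main}(1) to hold in every dimension without the words ``of finite rank'', but we do not prove this. The rank hypothesis is used to show that wild ramification grows steadily along the backward orbit, and to bound a conjugacy class in Section \ref{sec_proofsym}.
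\end{remark}

\subsection{Sketch of the proof}

A height argument reduces the nilpotent case to the case of finite rank. The rest of the proof has three steps.

\step1 By class field theory and Sen's theorem \cite{Sen72}, the backward orbit is deeply ramified above some prime $p$. Choose a generic sequence in it. Differentiation with respect to a uniformizer converges along this sequence to a derivation of $\overline{K(X)}$, whose operator norms record the ramification. As in \cite{JSX26}, we apply Yuan's equidistribution theorem at a finite place. Here it supplies one such derivation for every element of the geometric Galois group. They all lie in a space of dimension $k$, so many of them nearly coincide. This produces automorphisms of the generic preimage tree with large order and few conjugates.

\step2 These automorphisms give infinitely many correspondences on $X$ which preserve the ramification of $f$. We deduce that $f$ preserves a fibration and is essentially unramified along the fibres. By induction on the dimension, an iterate of $f$ preserves a log canonical divisor $K_X+\Delta$. We call such maps parabolic.

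\step3 We show that parabolic maps are exceptional. The Galois groups of exceptional maps are then described by means of the fundamental group of an AT-variety. Theorem \ref{thm_JSX} is used only at the end, to pass between virtual abelianity and preperiodicity.

\subsection*{Notations and Terminology}

We take $L$ very ample. The degree of a closed subset is the sum of the $L$-degrees of its components, and $\wh h$ is the canonical height. A sequence is \emph{generic} if each proper closed subset contains only finitely many of its terms. We enlarge $K$ by finite extensions whenever this is convenient.

The points with non-dense backward orbit form a proper closed set $\mathcal E_f$ with $f^{-1}(\mathcal E_f)=\mathcal E_f$; this is due to Dinh and Sibony, see \cite[Section 1.1]{JSX26}. By noetherianity and surjectivity, a closed set $Z$ with $f^{-1}(Z)\subset Z$ satisfies $f^{-1}(Z)=Z$. We fix a proper closed set $H_0\subset X$, containing the singular locus, such that $f$ is \'etale over $X\setminus H_0$. For $H\subset X$ we put $H^{[N]}:=\bigcup_{0\le l\le N}f^l(H)$.

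\subsection*{Organization of the paper}

Section \ref{sec_pre} collects lemmas on preimage trees, fibrations, heights and derivations. Sections \ref{sec_par} and \ref{sec_sym} are geometric, and contain the main parts of Steps 3 and 2. Step 1 is carried out in Section \ref{sec_wild}. Theorems \ref{thm_main} and \ref{thm_density} are proved in Section \ref{sec_final}.

\section{Preliminary}\label{sec_pre}

\subsection{Thick trees}

The following count is adapted from the proof of \cite[Lemma 7.10]{JSX26}.

\begin{lemma}\label{lem_count}
Let $\alpha$ be a point of $X$ over an algebraically closed extension of $K$.
\begin{enumerate}
\item If $V$ is closed of dimension at most $s$, then $\#(f^{-n}(\alpha)\cap V)\le d^{sn}\deg V$.
\item Let $H\supset H_0$ be a proper closed set with $\alpha\notin H^{[N]}$. Then at least $(1-d^{-N}\deg H)d^{kn}$ points $x\in f^{-n}(\alpha)$ satisfy $x,f(x),\dots,f^n(x)\notin H$.
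\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $V$ be irreducible of dimension $s$. Choose $s$ hyperplanes through $\alpha$ which cut $f^n(V)$ in a finite set, and apply B\'ezout's theorem to their pullbacks. For (2), the number $u_n$ of such points satisfies $u_0=1$ and $u_n\geq d^ku_{n-1}-\#(f^{-n}(\alpha)\cap H)$. The last term is zero for $n\le N$, and is always at most $d^{(k-1)n}\deg H$.
\end{proof}

\begin{definition}
A \emph{thick tree} $\cT$ with root $\alpha\in X(\Kb)$ is a sequence of sets $\cT_n\subset f^{-n}(\alpha)$ with $f(\cT_{n+1})\subset\cT_n$ and $\inf_n d^{-kn}\#\cT_n>0$. We write $G_\cT$ for the Galois group of the normal closure of $K(\cT)/K$. The tree is \emph{polycyclic} if $G_\cT$ is virtually solvable of finite rank.
\end{definition}

Since $X$ is normal, the fibres of $f$ have at most $d^k$ points. Hence $d^{-kn}\#\cT_n$ is non-increasing. After enlarging $K$ and adding conjugates, we may always assume that the root is rational and that $\cT$ is Galois stable. Then only primes $p\le d^k$ divide the order of $G_\cT$. Being polycyclic is unaffected by these operations, and passes to thick subtrees.

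\begin{lemma}\label{lem_prune}
The backward orbit of a non-exceptional point contains a thick tree. Every thick tree contains a thick tree disjoint from a given proper closed set $H$.
\end{lemma}

\begin{proof}
For the first assertion, apply Lemma \ref{lem_count}(2) to a point of the backward orbit outside $H_0^{[N]}$, with $N$ large. For the second, at most $\sum_{l\geq N}d^{(k-1)l}d^{k(n-l)}\deg H$ points of $\cT_n$ have an ancestor in $H$ at a level $l\in[N,n]$. If $N$ is large, the remaining points have positive density. They form finitely many trees rooted at level $N$, and one of these is thick.
\end{proof}

\subsection{Equivariant fibrations}

We use the following result of Meng and Zhang \cite[Theorem 1.3]{MZ18}: a surjective endomorphism of a projective variety which is a quotient of a $d$-polarized endomorphism by a dominant rational map is $d$-polarized. The next lemma is the usual Chow reduction. Here $\bk$ is $\Kb$ or $\C$.

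\begin{lemma}\label{lem_chow}
Let $F\supset\bk$ be a subfield of $\bk(X)$, algebraically closed in $\bk(X)$, with $f^*F\subset F$. Then $F$ has a normal projective model $B$ on which $f$ induces a $d$-polarized endomorphism $g$. The fibres over $B$ of the graph of $q:X\dashrightarrow B$ are the supports of effective cycles $C_b$ of constant dimension and degree. The general $C_b$ is reduced and irreducible, and $b\mapsto C_b$ is finite-to-one.
\end{lemma}

\begin{proof}
Take the closure, in the Chow variety of $X$, of the family of general fibres defined by $F$, and let $B$ be its normalization. The rational self-map $g$ of $B$ satisfies $f_*C_b=mC_{g(b)}$ for general $b$ and a fixed $m\geq1$. The identity $f_*C_b=mC_{b'}$ persists on the closure of the graph of $g$. So both projections of that closure are finite. As $B$ is normal, $g$ is a morphism, and it is $d$-polarized by the result just quoted.
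\end{proof}

\subsection{Degrees of small points}

For smooth $X$, exponential growth of the degrees of preimages was proved by Dinh and Yap \cite{DY25}. We give a short proof for normal $X$. The sections used in it resemble Looper's bases \cite{Loo24}.

\begin{lemma}\label{lem_degree}
For $\alpha\in X(K)$ there is $\kappa>0$ such that all but $o(d^{kn})$ points of $f^{-n}(\alpha)$ have degree at least $e^{\kappa n}$ over $K$, provided that $k\geq1$.
\end{lemma}

\begin{proof}
Below, $C$ denotes various constants independent of $j$. We claim that for large $j$, the points of degree at most $d^{j/4}$ and height at most $d^{-j}$ lie on a divisor of degree at most $C^j$. The lemma then follows from Lemma \ref{lem_count}(1), with $j=\lfloor\epsilon n\rfloor$ and $\epsilon$ small.

Give $L$ its canonical adelic metric. Choose $a\geq1$ and sections $b_1,\dots,b_{d^k}$ of $L^{\otimes a}$ which are linearly independent over $f^*K(X)$. The $d^{kj}$ products
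\[
b_{i_0}\cdot f^*b_{i_1}\cdots(f^{j-1})^*b_{i_{j-1}}
\]
are linearly independent sections of $L^{\otimes N}$, where $N\le ad^j$. A combination $s$ of them with coefficients $0,\pm1$ satisfies $\sup\|s\|_v\le C_v^j$ at each place $v$, with $C_v=1$ for almost all $v$.

Fix $\Kb\subset\C$. The map $f$ is Lipschitz on $X(\C)$. Using a resolution of singularities, we can therefore cover $X(\C)$ by at most $C^j$ sets $\phi(\frac14\mathbb D^k)$ of the following kind. The map $\phi:\mathbb D^k\to X(\C)$ is holomorphic on the unit polydisc, and for each $l<j$ the bundle $L^{\otimes a}$ has a frame of norm between $1/2$ and $2$ on $f^l\phi(\mathbb D^k)$. In the product of these frames, $\phi^*s$ is a function bounded by $C^j$, and so are its Taylor coefficients.

Put $T:=\lfloor d^{j/3}\rfloor$. The vectors of Taylor coefficients of order less than $T$ fall into at most $(C^j2^T)^{2T^k}<2^{d^{kj}}$ boxes of side $2^{-T}$. So two combinations with coefficients $0,1$ share a box. Their difference $s_\phi\ne0$ has norm at most $2^{-T/2}$ on $\phi(\frac14\mathbb D^k)$. Let $x$ be an algebraic point of this set, of degree at most $d^{j/4}$, with $s_\phi(x)\ne0$. Computing the height with $s_\phi$ gives
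\[
N\wh h(x)\geq C^{-1}Td^{-j/4}-Cj>a.
\]
Thus $\wh h(x)>d^{-j}$, and the divisor of $\prod_\phi s_\phi$ proves the claim.
\end{proof}

\subsection{Derivations of valued fields}

Let $\Omega$ be a field of characteristic zero with a non-archimedean absolute value satisfying $|p|=1/p$. A hat denotes completion. Let $\partial$ be a derivation from $\Omega$ to a complete valued extension, or to a finite power of one with the maximum norm. For a subfield $F$ put
\[
\|\partial\|_F:=\sup_{g\in F^\times}|\partial g|/|g|\in[0,\infty].
\]
If this is finite, $\partial|_F$ extends continuously to $\wh F$ with the same norm. Derivations extend uniquely to algebraic extensions, so the extension agrees with $\partial$ on elements algebraic over $F$. The proof of (1) below is the Taylor series argument familiar from $p$-adic differential equations.

\begin{lemma}\label{lem_der}
\begin{enumerate}
\item Suppose that $\partial(F_0)\subset\wh F_0$ and $\|\partial\|_{F_0}<\infty$. For finite extensions $F_1,\dots,F_s$ of $F_0$ in $\Omega$,
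\[
\|\partial\|_{F_1\cdots F_s}\le p^2\max_l\|\partial\|_{F_l}<\infty.
\]
\item If $F'/F$ is Galois of $p$-power degree and $\zeta_p\in F$, then $\|\partial\|_{F'}\le[F':F]^2\|\partial\|_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The derivation maps $\wh F_l=\wh F_0F_l$ to itself. It is bounded there, as one sees in a basis over $\wh F_0$. Let $\lambda>0$ be at least the maximum of the norms. The Taylor homomorphism $g\mapsto\sum_n\partial^ng\,z^n/n!$ sends each $\wh F_l$ into the Tate algebra of the disc $|z|\le(p^2\lambda)^{-1}$. It therefore sends the ring they generate, which is their compositum, into that algebra. A nonzero $g$ goes to a unit, and the constant term of a unit dominates. Hence $|\partial g|\le p^2\lambda|g|$.

(2) We may assume that $[F':F]=p$ and $\|\partial\|_F<\infty$. If $F'\subset\wh F$, the two norms agree. Otherwise the Galois group acts by isometries. Each $g\in F'$ is then a sum of eigenvectors $g_\chi$ with $|g_\chi|\le p|g|$. Since $g_\chi^p\in F$, logarithmic differentiation gives $|\partial g_\chi|\le p\|\partial\|_F|g_\chi|$.
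\end{proof}

\section{Parabolic maps and exceptional maps}\label{sec_par}

In this section and the next, divisors are taken over an algebraically closed field. For a prime divisor $P$, let $e(P)$ be the ramification index of $f$ along $P$. Call $P$ \emph{free} if infinitely many prime divisors are iterated preimages of $P$. If $P$ is not free, then $f$ permutes its iterated preimages. Hence the non-free divisors lie in $\mathcal E_f$ and are finite in number, and $P$ is free if and only if $f(P)$ is. A free divisor has a non-periodic iterated preimage. So it has an \emph{escaping chain}: a sequence $P=P_0,P_1,\dots$ with $f(P_{l+1})=P_l$ which eventually leaves every finite set.

\begin{definition}
The map $f$ is \emph{parabolic} if there is a $\Q$-valued function $a$ on prime divisors, equal to $1$ with finitely many exceptions, such that $a(P)=e(P)\,a(f(P))$ for all $P$.
\end{definition}

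This is the equation $K_X+\Delta=f^*(K_X+\Delta)$ for $\Delta=\sum(1-a(P))P$.

\begin{theorem}\label{thm_par}
A parabolic polarized endomorphism is exceptional.
\end{theorem}

Closely related structure theorems for dlt pairs, and for varieties of klt type, are due to Moraga, Y\'a\~nez and Yeong \cite{MYY24}. We have no control on the singularities of $X$, so we give a direct proof. By spreading out and specializing, we may work over $\C$.

\subsection{\'Etale systems}

An \emph{\'etale system} $(X,f,U)$ is a polarized endomorphism $f$ of a normal projective variety $X$, together with a smooth dense open set $U=f^{-1}(U)$ on which $f$ is \'etale. By Lemma \ref{lem_count}(1), each point of $U$ has a dense backward orbit.

\begin{lemma}\label{lem_orbifold}
If $f$ is parabolic, there are an \'etale system $(X',f',U)$ and a finite equivariant surjection $X'\to X$ under which $U$ is the preimage of $X\setminus\mathcal E_f$.
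\end{lemma}

\begin{proof}
Put $U_0:=X\setminus\mathcal E_f$. A prime divisor $P$ of $U_0$ is free. An escaping chain shows that $\nu(P):=1/a(P)$ is a positive integer, and $\nu(f(P))=e(P)\nu(P)$. Call a finite normal cover of $U_0$ \emph{admissible} if its ramification indices over each $P$ divide $\nu(P)$. The maps $f^n$ are admissible. By Abhyankar's lemma, so are composita of admissible covers and components of their pullbacks by $f$.

Let $U_1$ be the smooth locus of $U_0$ minus the divisors with $\nu>1$. Admissible covers are \'etale over $U_1$ by purity, so there are finitely many of each degree. The open sets $f^n(U_1)$ cover $U_0$; suppose that those with $n\le n_0$ suffice. Let $U\to U_0$ be the compositum of all admissible covers of degree at most $d^{kn_0}$. It is Galois, and for each $n\le n_0$ it factors as $f^n\circ p_n$ with $p_n:U\to U_0$ admissible. Every point of $U$ has a Galois translate in some $p_n^{-1}(U_1)$. Hence $U$ is smooth, and its ramification index over $P$ is exactly $\nu(P)$.

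By construction $U$ dominates a component of its own pullback by $f$. So $f$ lifts to the normalization $X'$ of $X$ in $U$. On $U$ the lift is unramified in codimension one, hence \'etale.
\end{proof}

In the same way, the map of an \'etale system lifts to the compositum of all \'etale covers of $U$ of bounded degree. Thus every connected finite \'etale cover of $U$ is dominated by one which again belongs to an \'etale system.

Let $(X,f,U)$ be an \'etale system with $k\geq1$. Repelling periodic points are Zariski dense \cite[Proposition 4.8]{JSX26}. After passing to an iterate, we fix a repelling fixed point $o\in U$. Let $\Psi:(\widetilde U,\tilde o)\to(U,o)$ be the universal cover and $\Pi$ its deck group. Let $\Lambda$ be the automorphism of $\widetilde U$ which lifts $f$ and fixes $\tilde o$. Then $\Lambda\Pi\Lambda^{-1}$ has finite index in $\Pi$. For $\gamma\in\Pi$ put $\gamma_n:=\Lambda^{-n}\gamma\Lambda^n$.

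\begin{proposition}\label{prop_nilp}
We have $\Lambda^{-n}\to\tilde o$ locally uniformly, and $\Pi$ is virtually nilpotent.
\end{proposition}

\begin{proof}
Consider the holomorphic maps $h:\widetilde U\to X$ with $f^n\circ h=f^{n'}\circ\Psi$ for some $n\geq n'\geq0$. They form a normal family, by the following argument of Ueda \cite{Ued98}. Let $\hat f$ be a homogeneous lift of $f$ to the punctured affine cone over $X$. Its Green function satisfies $\mathcal G\circ\hat f=d\mathcal G$ and $\mathcal G=\log\|\cdot\|+O(1)$. On a ball in $\widetilde U$ fix a lift $\hat\Psi$ of $\Psi$. Extracting a root, we find a lift $\hat h$ with $\hat f^n\hat h=\hat f^{n'}\hat\Psi$. Then $\mathcal G\circ\hat h=d^{n'-n}\mathcal G\circ\hat\Psi$ is locally uniformly bounded, and Montel's theorem applies.

In particular the maps $\Psi\Lambda^{-n}$ form a normal family. They tend to $o$ near $\tilde o$, hence everywhere. Since $\Lambda$ fixes $\tilde o$, this gives $\Lambda^{-n}\to\tilde o$. By the normal form for contractions \cite[Appendix]{RR88}, we may identify $(\widetilde U,\tilde o)$ with $(\C^k,0)$ so that $\Lambda$ is a triangular polynomial automorphism. The maps $\Lambda^n$, $n\in\Z$, then have bounded degree. As $n\to+\infty$, the coefficients of $\Lambda^n$ grow at most exponentially and those of $\Lambda^{-n}$ decay exponentially.

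The maps $\Psi\gamma_n$, for all $\gamma$ and $n$, form a normal family too, and $\gamma_n(0)\to0$ for each $\gamma$. So there are balls $B'\subset B$ about $0$, independent of $\gamma$, such that $\gamma_n(B')\subset B$ for $n\geq n(\gamma)$. Equivalently, $\gamma(\Lambda^nB')\subset\Lambda^nB$. Hence there are constants $b_1,b_2>1$ such that $\|\gamma(z)\|\le b_2^n$ whenever $\|z\|\le b_1^n$ and $n$ is large. Thus all $\gamma\in\Pi$ are polynomial of bounded degree.

The same is then true in the group $\bigcup_n\Lambda^{-n}\Pi\Lambda^n$. It acts faithfully on the finite-dimensional space spanned by the coordinates of its elements, so we view it inside some $\GL_N(\C)$. Each $\Lambda^{-n}\Pi\Lambda^n$ is discrete. By Cauchy's estimates for $\gamma_n^{\pm1}$ on $B'$, one compact subset of $\GL_N(\C)$ contains a tail of every sequence $(\gamma_n)$. The limit along a nonprincipal ultrafilter defines a homomorphism $\rho(\gamma):=\lim\gamma_n$ with relatively compact image.

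By Zassenhaus' lemma \cite[Theorem 8.16]{Rag72}, there is an open neighbourhood $O$ of $1$ such that discrete groups generated by elements of $O$ are nilpotent. By compactness, $\rho^{-1}(O)$ generates a subgroup $\Pi'$ of finite index. As $\Pi$ is finitely generated, finitely many elements of $\rho^{-1}(O)$ generate $\Pi'$. For suitable $n$ their conjugates by $\Lambda^n$ all lie in $O$. So $\Pi'$ is nilpotent.
\end{proof}

\begin{proposition}\label{prop_AT}
In an \'etale system, some connected finite \'etale cover of $U$ is an AT-variety.
\end{proposition}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Passing to a cover, we may assume that $\Pi$ is torsion-free and nilpotent. It is nontrivial since $\deg f>1$. So its centre $Z$ is infinite, and $\Pi/Z$ is torsion-free. Let $\Aut_L(X)$ be the algebraic group of automorphisms fixing the numerical class of $L$.

\step1 We construct a group action. Roots are unique in $\Pi$, so an element which centralizes a subgroup of finite index is central. Hence $\Lambda Z\Lambda^{-1}\subset Z$. For $z\in Z$, the map $z_n$ commutes with $\Pi$. It descends to a deck transformation of $f^n:U\to U$, which extends to an element of $\Aut_L(X)$. As $z$ varies we get a finite abelian group $S_n$, and $S_n\subset S_{n+1}$. If $z\ne1$, then $z_n\notin\Pi$ for large $n$, because $z_n(\tilde o)\to\tilde o$. So $\bigcup S_n$ is infinite.

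Let $S$ be the identity component of the Zariski closure of $\bigcup S_n$. It is commutative of dimension $s\geq1$, and it preserves $U$. We have $f\circ z_n=z_{n-1}\circ f$ on $X$. Taking the closure of this relation gives an isogeny $\varphi:S\to S$ with $f\circ h=\varphi(h)\circ f$ for $h\in S$.

\step2 The action on $U$ is free. Suppose that $h\in S$ fixes $x\in U$. Since $S$ is connected, $h$ acts on $\pi_1(U,x)$ by an inner automorphism. This has finite order, as the stabilizer of $x$ has finitely many components. So it is trivial. Therefore $h$ lifts through $f^n$ to an element $h^{(n)}\in\Aut_L(X)$ which fixes all $d^{kn}$ points of $f^{-n}(x)$. Fixed loci of elements of $\Aut_L(X)$ have bounded degree. By Lemma \ref{lem_count}(1), $h^{(n)}=1$ for large $n$, and so $h=1$.

The isogeny $\varphi$ is bijective on the unipotent part $S_u$ of $S$. So $f$ has degree one on $\overline{S_uo}$, which forces $S_u=1$. Thus $S$ is semiabelian.

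\step3 We form the quotient. The map $f:Sx\to Sf(x)$ has degree $\deg\varphi$, and the case $x=o$ shows that $\deg\varphi=d^s$. Hence $\deg\overline{Sx}=\deg\overline{Sf(x)}$. This degree is constant on a dense open set, which meets the backward orbit of every point of $U$. So it has a constant value $\delta$ on $U$.

Apply Lemma \ref{lem_chow} to $F=\C(X)^S$. The general $C_b$ is an orbit closure, so every $C_b$ is $S$-invariant of degree $\delta$. If $C_b$ contains $x\in U$, it therefore equals $\overline{Sx}$. By Zariski's main theorem, $q$ is a morphism on $U$, and its fibres are the orbits.

Let $b\in V:=q(U)$. A general linear space of codimension $s$ meets $C_b$ in $\delta$ distinct points of $U$. Intersecting it with the nearby cycles gives a finite cover of degree $\delta$ of a neighbourhood of $b$. It has $\delta$ points over $b$ and $B$ is normal, so its normalization is \'etale over $b$. Thus $V$ is open and $q$ has \'etale-local sections. A section over $V'\to V$ gives a bijection $S\times V'\to U\times_VV'$, which is an isomorphism since the target is smooth. So $U\to V$ is an $S$-torsor. As $g(V)=V$, it follows that $(B,g,V)$ is an \'etale system.

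\step4 By induction, a finite \'etale cover $U'$ of $U$ is an $S$-torsor over an AT-variety $Y\to A$. Write $S$ as an extension of an abelian variety $A'$ by a torus $T'$. Torsors under an abelian variety over a smooth variety have finite order \cite[Chapter XIII]{Ray70}. So $U'/T'$ becomes trivial on a connected finite \'etale cover of $Y$, and such a cover is again an AT-variety \cite[Proposition 3.7]{JSX26}. We may thus assume that $U'$ is a $T'$-torsor over $Y\times A'$. Every line bundle on $Y\times A'$ comes from $A\times A'$. Hence $U'$ is a torsor under a torus over $A\times A'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_par}}

By Lemma \ref{lem_orbifold}, Proposition \ref{prop_AT} and \cite[Proposition 3.7]{JSX26}, we may assume that $(X,f,U)$ is an \'etale system in which $U\to A$ is a torsor under a torus $T$. By \cite[Lemma 3.2]{JSX26}, $f$ induces a self-map $f_A$ of $A$ and an isogeny $f_T$ of $T$. The map $f_A$ is $d$-polarized by \cite[Theorem 1.3]{MZ18}. So it has a fixed point, which we take as the origin. It remains to show that $f_T^l=[d^l]$ for some $l\geq1$.

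Identify the fibre over the origin with $T$, and trivialize $L$ on it. Sections of powers of $L$ become Laurent polynomials. Let $\mathcal P$ be the convex hull of the exponents occurring in $H^0(X,L)$. It has full dimension because $L$ is very ample. For each monomial valuation, all base-point-free subsystems of $H^0(X,L^{\otimes d})$ have the same minimal value. So they have the same Newton polytope. Applying this to $f^*H^0(X,L)$ and to the $d$-fold products from $H^0(X,L)$ shows that $f_T^*\mathcal P$ is a translate of $d\mathcal P$. Hence $d^{-1}f_T^*$ permutes the differences of vertices of $\mathcal P$, and has finite order. \qed

\section{Almost central symmetries and invariant fibrations}\label{sec_sym}

Let $\bk=\Kb$ and let $t$ be a geometric generic point of $X$. The absolute Galois group $\Gamma$ of $\bk(t)$ acts on the finite tree $T_m:=\bigsqcup_{l\le m}f^{-l}(t)$, transitively on each level.

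\begin{definition}\label{def_sym}
The map $f$ has \emph{almost central symmetries} if for every $Q$ there are $J$ and $D$ with the following property. For infinitely many $m$, some automorphism $\sigma_m$ of $T_{m+J}$ is trivial on $T_m$, has a cycle of length at least $Q$, and has at most $D$ conjugates under $\Gamma$.
\end{definition}

\subsection{Periodic covers}

A \emph{cover} is a finite extension $Z$ of $\bk(X)$, or the normalization of $X$ in it. Its pullback $f^*Z$ is an \'etale algebra over $\bk(X)$. Call $Z$ \emph{periodic} if $(f^n)^*Z\simeq Z$ for some $n\geq1$. Then $(f^n)^*$ permutes the subcovers of $Z$. For suitable $n$, it also permutes the factors of a tensor product of periodic covers. So subcovers, composita and Galois closures of periodic covers are periodic. We call $f$ \emph{saturated} if no periodic cover ramifies over a free divisor.

\begin{lemma}\label{lem_sat}
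There are a cover $\pi:X'\to X$ and an isomorphism $(f^n)^*X'\simeq X'$ such that the resulting lift $f'$ of $f^n$ is saturated. If an iterate of $f'$ is parabolic, so is an iterate of $f$.
\end{lemma}

\begin{proof}
Let $Z$ be a periodic Galois cover and $\nu_Z(P)$ its ramification index over a free divisor $P$. Fix an escaping chain $(P_l)$. For large multiples $n$ of the period, $(f^n)^*Z\simeq Z$ is unramified over $P_n$. So $\nu_Z(P)$ divides the finite product $\prod_{l\geq1}e(P_l)$, which is independent of $Z$. If $\nu_Z(P)>1$, then $P$ is a forward image of a ramification divisor of $f$. It is also preperiodic, since $Z$ ramifies over $f^n(P)$ for all multiples $n$ of the period. Only finitely many divisors have both properties.

Hence a single periodic Galois cover $X'$ maximizes all the $\nu_Z(P)$. A periodic cover of $X'$ for $f'$ is periodic over $X$, and free divisors of $X'$ lie over free divisors of $X$. So $f'$ is saturated.

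For the last assertion, replace $n$ by a multiple so that $f'$ is parabolic, with function $a'$. Put $a(P):=\min a'(P')/e_\pi(P')$, where $P'$ runs over the divisors above $P$ and $e_\pi$ is the ramification index of $\pi$. Since $X'$ is the normalization of $X'\times_{X,f^n}X$, the map $f'$ sends the divisors above $P$ onto those above $f^n(P)$. Multiplicativity of ramification indices now shows that $a$ makes $f^n$ parabolic.
\end{proof}

\subsection{Construction of the fibration}

Given a subfield $F\subset\bk(X)$, a prime divisor $P$ is \emph{horizontal} if $\ord_P$ vanishes on $F^\times$. The last step of the next proof follows the principle that infinitely many invariant hypersurfaces yield a first integral; see \cite{BMT22} for its history.

\begin{proposition}\label{prop_fib}
Let $k\geq1$, and let $f$ be saturated with almost central symmetries. Then there is a field $F$ as in Lemma \ref{lem_chow}, of transcendence degree less than $k$, such that $e(P)=1$ for every free horizontal divisor $P$.
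\end{proposition}

\begin{proof}
Consider the irreducible components $W$ of the varieties $X\times_{f^J}X$, $J\geq0$. Let $\cW$ be the set of those for which both projections of $(f\times f)^l(W)$ are periodic covers of $X$, for all $l\geq0$. We first show that $\cW$ is infinite. Fix $Q$, and take $J$, $D$ and $\sigma_m$ as in Definition \ref{def_sym}.

\step1 Let $Z_m$ be the Galois cover fixed by the elements of $\Gamma$ which commute with all conjugates of $\sigma_m$. Its degree is at most $D!$. Choose $N$ with $\epsilon:=d^{-N}\deg H_0<1/(2D^2)$. We claim that $Z_m$ is unramified over every prime divisor $P\not\subset H_0^{[N]}$.

Let $\tau\in\Gamma$ be an inertia element at $P$. Apply Lemma \ref{lem_count}(2) to a geometric generic point of $P$. The map $f^{m+J}$ is \'etale at the points counted there, so $\tau$ moves a proportion at most $\epsilon$ of the leaves of $T_{m+J}$. If $\sigma$ is a conjugate of $\sigma_m$, the commutator $[\tau,\sigma]$ moves a proportion at most $2\epsilon$. It is a quotient of two conjugates of $\sigma_m$, so it has at most $D^2$ conjugates. If it were nontrivial, their supports would cover all leaves, by transitivity. This is impossible, and the claim follows.

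By purity, there are only finitely many such covers of bounded degree. We may assume that $Z_m=Z$ is independent of $m$.

\step2 Let $u$ be a leaf in a cycle of $\sigma_m$ of length at least $Q$. For $0\le s<Q$, the locus $W_s$ of $(u,\sigma_m^su)$ is a component of $X\times_{f^J}X$. We may assume that the $W_s$ are independent of $m$. Their union has degree at least $Q$ over $X$.

For $u'=f^l(u)$ with $l\le J$, the points $u'$ and $\sigma_m^su'$ generate the same field over $Z$. All factors of $(f^n)^*Z$ are isomorphic to a single cover $Z^{(n)}$. So each projection of $(f\times f)^l(W_s)$ is a subcover of $Z^{(n)}$ for infinitely many $n$. The degree of $Z^{(n)}$ is constant for $n\geq n_0$. For these $n$, every subcover of $Z^{(n)}$ is the pullback of one of the finitely many subcovers of $Z^{(n_0)}$. A cover which arises from the same subcover for two values of $n$ is periodic. For $l\geq J$ the image of $W_s$ is the diagonal. Thus $W_s\in\cW$. Since $Q$ was arbitrary, $\cW$ is infinite.

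\step3 Put $R:=\sum_{P\text{ free}}(e(P)-1)P$. Let $W\in\cW$, let $\pi_1,\pi_2$ be the projections of its normalization, and let $P$ be a prime divisor on that normalization. Since $f^J\pi_1=f^J\pi_2$, the divisor $\pi_1(P)$ is free if and only if $\pi_2(P)$ is. In that case, by saturation, the projections of $W$ and of $(f\times f)(W)$ are unramified at $P$ and at its image. So $e(\pi_1P)$ and $e(\pi_2P)$ both equal the ramification index of $W\to(f\times f)(W)$ at $P$. Hence $\pi_1^*R=\pi_2^*R$. As $\cW$ is stable under $f\times f$,
\begin{equation}\label{eq_inv}
\pi_1^*\chi(f^*)R=\pi_2^*\chi(f^*)R\qquad\text{for all }\chi\in\Z[z].
\end{equation}

\step4 The class group of $X$ is an extension of a finitely generated group by an abelian variety, on which $f^*$ acts as an endomorphism. So there are $\chi\ne0$ and $g\in\bk(X)^\times$ with $\chi(f^*)R=\operatorname{div}g$. Put $g_l:=g\circ f^l$. By \eqref{eq_inv}, $\pi_1^*g_l/\pi_2^*g_l$ is constant on each $W\in\cW$.

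Choose a polynomial relation among $g_0,\dots,g_k$ with as few monomials as possible. On each $W$, all its monomials are multiplied by the same constant, for otherwise we would obtain a shorter relation. So the ratio $g'$ of two of these monomials satisfies $\pi_1^*g'=\pi_2^*g'$ on every $W\in\cW$, and the same holds for all $g'\circ f^l$. Moreover $\operatorname{div}g'=\chi'(f^*)R$ with $\chi'\ne0$.

Let $F$ be the algebraic closure in $\bk(X)$ of $\bk(g'\circ f^l:l\geq0)$. Then $f^*F\subset F$. Since $\cW$ is infinite, $F$ has transcendence degree less than $k$. As $F/f^*F$ is algebraic, $P$ is horizontal if and only if $f(P)$ is. So the horizontal part $R_h$ of $R$ satisfies $\chi'(f^*)R_h=0$. The divisors $(f^l)^*R_h$ therefore involve only finitely many prime divisors. The components of $R_h$ are free, so $R_h=0$.
\end{proof}

\section{Symmetries from wild ramification}\label{sec_wild}

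The goal of this section is the following theorem.

\begin{theorem}\label{thm_sym}
If $k\geq1$ and $f$ has a polycyclic thick tree $\cT$, then $f$ has almost central symmetries.
\end{theorem}

Put $G:=G_\cT$, and let $I_w\subset G$ be the inertia group at a place $w$ of $\Kb$. We refer to \cite[Chapter 4]{DDMS99} for uniform pro-$p$ groups. For such a group $G_p$ we write $G_p(i):=G_p^{p^i}$.

\subsection{Ramification in Lie towers}

\begin{lemma}\label{lem_lie}
After a finite extension of $K$, we have $G=\prod_{p\le d^k}G_p$ with each $G_p$ uniform, and $\zeta_p\in K$ for these $p$. Moreover, there is $c\geq1$ such that for all $p$ and all large $i$:
\begin{enumerate}
\item $G_p(i-c)/G_p(i)$ is central in $G/G_p(i)$;
\item $G_p(i-1)$ lies in the group generated by $G_p(i)$ and the $I_w\cap G_p(i-c)$ with $w\mid p$.
\end{enumerate}
\end{lemma}

\begin{proof}
First adjoin the $\zeta_p$. Each Sylow subgroup $P$ of $G$ is finitely generated, so some open normal subgroup meets $P$ inside its Frattini subgroup. By Tate's criterion \cite{Tat64}, such a subgroup has a normal $p$-complement. Intersecting over $p$, we get an open pronilpotent subgroup. A pro-$p$ group of finite rank is virtually uniform. This proves the first assertion, without using solvability.

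Let $\mathfrak g=\log G_p$, and let $\mathfrak a$ be the intersection of $\mathfrak g$ with the $\Q_p$-span of the sets $\log(I_w\cap G_p)$, $w\mid p$. It is an ideal, and $G_p/\exp\mathfrak a$ is a solvable uniform group, unramified above $p$. If it were nontrivial, it would have a quotient $\Z_p$. But every $\Z_p$-extension of $K$ ramifies above $p$. So $\mathfrak a=\mathfrak g$.

Choose $c$ such that the $\Z_p$-span of these logarithms contains $p^{c-1}\mathfrak g$. For $i\geq2c$, the logarithm is a group isomorphism $G_p(i-c)/G_p(i)\simeq p^{i-c}\mathfrak g/p^i\mathfrak g$. This gives (2). Finally, replace $K$ by the fixed field of $\prod G_p(c)$. This shifts the filtration, preserves (2), and gives (1).
\end{proof}

For a fixed $p$, let $K_i$ be the fixed field of $G_p(i)\times\prod_{\ell\ne p}G_\ell$, and let $K^{(p)}$ be the fixed field of $G_p$. We write $\mathfrak d$ for the different.

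\begin{lemma}\label{lem_sen}
There are $C\geq1$ and $\rho<1$ such that the following holds for all large $i$. Let $w\mid v\mid p$ be places of $\Kb$ and $K$ with $I_w\cap G_p\ne1$. Let $K'\subset K^{(p)}$ be finite Galois over $K$, and let $M$ be the completion of $K'K_i$ at $w$, with uniformizer $\varpi$. Then
\[
C^{-1}p^{-i}\le|\mathfrak d_{M/K_v}|\le Cp^{-i},\qquad
|\tau\varpi-\varpi|\le\rho|\varpi|\quad\text{for }\tau\in I_w\cap G_p(i-c).
\]
\end{lemma}

\begin{proof}
Adjoining $K'$ is a tame extension. It changes the different by a bounded factor and does not change $|\tau\varpi/\varpi-1|$. So we may take $K'=K$. Up to conjugacy there are finitely many $w$, and we fix one.

The group $I:=I_w\cap G_p$ is infinite. Let $e$ be the absolute ramification index of $K_v$. Sen's theorem \cite{Sen72} gives a constant $c'$ such that the upper ramification groups satisfy
\[
I\cap G_p(l+c')\subset I^{el}\subset I\cap G_p(l-c')\qquad(l\geq c').
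\]
Let $\bar I^u$ be the image of $I^u$ in $\Gal(K_i/K)$. In the normalized valuation of $K_v$, the different has valuation $\int_{-1}^\infty(1-1/\#\bar I^u)\,du=ei+O(1)$. For $u=e(i-c-c')$ we have $\tau\in I^u$, and $\#\bar I^{u-1}$ is bounded. The lower index corresponding to $u$ is at least $\#\bar I^0/\#\bar I^{u-1}$. This is at least a fixed fraction of the ramification index, which gives $\rho$.
\end{proof}

\subsection{A generic limit of the tree}

For $x\in\cT$, let $i_p(x)$ be the least $i\geq0$ such that $G_p(i)$ fixes $x$. Choose $C_1$ with $2^{C_1}\geq d^k$. If $x,x'\in\cT$ and $f(x')=x$, then $i_p(x)\le i_p(x')\le i_p(x)+C_1$.

\begin{lemma}\label{lem_seq}
There are a prime $p$, a number $\kappa>0$ and a generic sequence $x_n\in\cT$ with $\wh h(x_n)\to0$ and $i_p(x_n)\geq n$, such that for all $m\le n$,
\begin{equation}\label{eq_growth}
f^{-m}(x_n)\subset\cT\qquad\text{and}\qquad\max_{x\in f^{-m}(x_n)}i_p(x)\geq i_p(x_n)+\kappa m.
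\end{equation}
\end{lemma}

\begin{proof}
We have $[K(x):K]\le\prod_pp^{i_p(x)\dim G_p}$. By Lemma \ref{lem_degree}, there are $p$ and $\kappa>0$ such that the mean of $i_p$ on $\cT_l$ is at least $2\kappa l$ for infinitely many $l$.

Fix $n$ and a proper closed set $H$. Call $x\in\cT_l$ \emph{bad} if $l<n$, or $x\in H$, or $f^{-n}(x)\not\subset\cT_{l+n}$. There are $o(d^{kl})$ bad vertices in $\cT_l$, by Lemma \ref{lem_count}(1) and the convergence of $d^{-kl}\#\cT_l$. So the path from the root to a random vertex of $\cT_l$ contains $o(l)$ bad vertices on average.

Suppose that \eqref{eq_growth} fails, for some $m\le n$, at every vertex with $i_p\geq n$ which is not bad. Consider the part of a path on which $i_p\geq n$. We can cut it into single steps from bad vertices, segments of length $m\le n$ along which $i_p$ grows by less than $\kappa m$, and one final segment of length less than $n$. The mean of $i_p$ on $\cT_l$ is then at most $\kappa l+o(l)$, a contradiction. Hence we can choose $x_n$ not bad, and we let $H$ increase with $n$ through an exhaustive sequence of proper closed sets.
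\end{proof}

Fix a nonprincipal ultrafilter on $\mathbb N$. Limits in $n$ and the words ``almost all $n$'' refer to it. Then $t:=(x_n)$ is a generic point of $X$ with values in the ultrapower of $\Kb$. Let $\Omega$ be the algebraic closure of $K(t)$ in this ultrapower; it is countable. Put
\[
\Gamma:=\Gal(\Omega/\Kb(t)),\quad Y_m:=K(f^{-m}(t)),\quad i_n:=i_p(x_n),\quad
\lambda(m):=\lim_n\Bigl(\max_{f^{-m}(x_n)}i_p-i_n\Bigr).
\]
Then $\lambda(0)=0$, $\lambda(m)\geq\kappa m$, and $0\le\lambda(m+1)-\lambda(m)\le C_1$.

Choose finite Galois extensions $K_n'\subset K^{(p)}$ of $K$ such that $f^{-n}(x_n)$ is defined over $\bigcup_iK_n'K_i$. Let $F_i\subset\Omega$ be the field of elements represented by sequences $g_n\in K_n'K_{i_n+i}$. Then
\begin{equation}\label{eq_YF}
Y_m\subset F_{\lambda(m)}.
\end{equation}

Suppose that $\lambda(m)\geq c$. Call a place $v\mid p$ of $K$ \emph{active at level $m$} if, for almost all $n$ and for every $w\mid v$, the group $I_w\cap G_p(i_n+\lambda(m)-c)$ acts nontrivially on $f^{-m}(x_n)$. Such a place exists. Indeed, for almost all $n$, Lemma \ref{lem_lie}(2) gives one $w$ with this property, and Lemma \ref{lem_lie}(1) extends it to all conjugates of $w$.

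\begin{lemma}\label{lem_equi}
For each $v\mid p$ there is an absolute value $|\cdot|$ on $\Omega$, extending $v$, with the following property. For every $\gamma\in\Gamma$ there are places $w_n\mid v$ of $\Kb$ such that $|\gamma g|=\lim|g_n|_{w_n}$ for all $g=(g_n)\in\Omega$.
\end{lemma}

\begin{proof}
The canonical measure $\mu$ on the Berkovich space $X_{K_v}^{\rm an}$ gives no mass to proper subvarieties \cite{CT09}. So some point of its support is an absolute value on $K(t)$. Extend it to $\Omega$ in any way.

Let $E/K(t)$ be finite Galois, and let $X_E$ be the normalization of $X$ in $E$. The inclusion $E\subset\Omega$ gives points $y_n\in X_E(\Kb)$ above $x_n$ for almost all $n$. They are generic and small for the pullback of the canonically metrized bundle $L$. By Yuan's theorem \cite[Theorem 3.1]{Yua08}, their Galois orbits equidistribute to the associated measure $\mu_E$ on $(X_E)_{K_v}^{\rm an}$.

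The measure $\mu_E$ is invariant under $\Gal(E/K(t))$ and projects to $\mu$. Its support is thus the full preimage of the support of $\mu$, and contains the point $g\mapsto|\gamma g|$. So on any finite subset of $E$, and to any precision, this point is approximated by $g\mapsto|g_n|_w$ for some $w\mid v$, for almost all $n$. Since $\Omega$ is countable, a diagonal choice gives the $w_n$.
\end{proof}

\subsection{Construction of derivations}

The derivations below come from the modules of differentials of local fields, whose use in $p$-adic Hodge theory goes back to Fontaine \cite{Fon82}.

\begin{proposition}\label{prop_der}
There is $C\geq1$ with the following property. Let $v$ be active at some level, and give $\Omega$ the absolute value of Lemma \ref{lem_equi}. For every $\gamma\in\Gamma$ there is a $K$-derivation $\partial_\gamma:\Omega\to\wh\Omega^k$ such that:
\begin{enumerate}
\item for each finite extension $Z$ of $K(t)$, we have $\|\partial_\gamma\|_{Z\cdot\gamma(F_i)}\le Cp^i$ for all large $i$;
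\item $\|\partial_\gamma\|_{Y_m}\geq C^{-1}p^{\lambda(m)}$ whenever $v$ is active at level $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Implied constants depend only on $p$ and on the constants of Lemma \ref{lem_sen}. Take $w_n$ as in Lemma \ref{lem_equi}. Let $\mathbf C$ be the field of bounded sequences in the completions of $(\Kb,w_n)$, modulo null sequences. It is complete, it contains $\Omega$, and it induces on $\Omega$ the absolute value $g\mapsto|\gamma g|$. Let $M_{n,i}$ be the completion of $K_n'K_{i_n+i}$ at $w_n$, and let $\cM_i\subset\mathbf C$ be the subfield given by sequences in $M_{n,i}$. It is complete, finite over $\cM_0$, and contains $F_i$.

\step1 Fix $i\geq0$ and uniformizers $\varpi_n$ of $M_{n,i}$. For $g=(g_n)\in\cM_i$, write $g_n=P_n(\varpi_n)$. Here $P_n$ has coefficients in the maximal unramified subextension of $M_{n,i}/K_v$, and degree less than the ramification index. Put
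\[
D_ig:=(P_n'(\varpi_n)).
\]
The nonzero terms of $P_n(\varpi_n)$ have distinct absolute values, so $|P_n^{(s)}(\varpi_n)/s!|\le|g_n||\varpi_n|^{-s}$. By Lemma \ref{lem_sen}, $|\varpi_n|\to1$, and the derivative at $\varpi_n$ of its Eisenstein polynomial tends to zero. Hence $D_ig$ is well defined, and may be computed from polynomials of any degree with bounded coefficients. It follows that $D_i$ is a $K$-derivation of $\cM_i$, that $D_i^sg=(P_n^{(s)}(\varpi_n))$, and that
\begin{equation}\label{eq_div}
|D_i^sg/s!|\le|g|\qquad(s\geq0).
\end{equation}

Writing a uniformizer of $M_{n,0}$ as a polynomial in $\varpi_n$, we get $D_i=\eta_iD_0$ on $\cM_0$, where
\[
|\eta_i|=\lim|\mathfrak d_{M_{n,i}/M_{n,0}}|\asymp p^{-i}.
\]
Let $\partial$ be the extension of $D_0$ to the algebraic closure of $\cM_0$, which contains $\Omega$. Then $\partial=\eta_i^{-1}D_i$ on $\cM_i$, so $\|\partial\|_{\cM_i}\ll p^i$. For a finite extension $Z$ of $K(t)$, Lemma \ref{lem_der}(1) applied to $Z\cM_0$ and $\cM_i$ gives
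\begin{equation}\label{eq_upper}
\|\partial\|_{ZF_i}\ll p^i\qquad\text{for all large }i.
\end{equation}

\step2 Let $v$ be active at level $m$, and put $i=\lambda(m)$. There are $\tau_n\in I_{w_n}\cap G_p(i_n+i-c)$ such that $\tau=(\tau_n)$ acts on $Y_m$ with order $p$. Put $z:=(\tau_n\varpi_n-\varpi_n)$, so that $|z|\le\rho$. For $g\in\cM_i$, Taylor's formula reads
\[
\tau g-g=\sum_{s\geq1}\frac{z^s}{s}\cdot\frac{D_i^{s-1}(D_ig)}{(s-1)!}.
\]
It passes to the limit in $n$ because its $s$-th term is at most $\rho^s|g_n|$ at each stage. By \eqref{eq_div}, $|\tau g-g|\le(\max_ss\rho^s)\,|D_ig|$. Take $g\in Y_m^\times$ with $\tau g=\zeta_pg$. Then $|D_ig|\gg|g|$, and therefore
\begin{equation}\label{eq_lower}
\|\partial\|_{Y_m}\gg p^{\lambda(m)}.
\end{equation}

\step3 The map $\gamma^{-1}:\Omega\to\mathbf C$ is an isometry for the absolute value of Lemma \ref{lem_equi}. It makes $\mathbf C$ a normed space over $\wh\Omega$. The values of $\partial\circ\gamma^{-1}$ span a subspace of dimension at most $k$. Over a complete field, such a space has a basis in which its norm is within a factor $4$ of the maximum norm. Let $\partial_\gamma$ be the vector of coordinates of $\partial\circ\gamma^{-1}$ in this basis, completed by zeros. Since $\gamma(Y_m)=Y_m$, both assertions follow from \eqref{eq_upper} and \eqref{eq_lower}.
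\end{proof}

\subsection{Proof of Theorem \ref{thm_sym}}\label{sec_proofsym}

Fix $Q$. Let $j\geq c$ be a large integer, and choose $J$ with $\kappa J>j$. Since $\lambda(m)\geq\kappa m$, there is an infinite set $\mathcal N$ of integers $m$ with $\lambda(m+J)\geq\lambda(m)+j$. Shrinking $\mathcal N$, we may assume that one place $v$ is active at level $m+J$ for all $m\in\mathcal N$. Take $C$ and $\partial_\gamma$ from Proposition \ref{prop_der}. Note that $C$ does not depend on $j$.

\step1 We replace many of the $\partial_\gamma$ by a single derivation. For a $K$-derivation $\partial:\Omega\to\wh\Omega$, put
\[
N(\partial):=\sup_Z\,\limsup_{m\to\infty}\,p^{-\lambda(m)}\|\partial\|_{ZY_m},
\]
where $Z$ runs over the finite extensions of $K(t)$. The derivations with $N(\partial)<\infty$ form a vector space $V$ over $\wh\Omega$, on which $N$ is a seminorm. It contains the components of every $\partial_\gamma$, by \eqref{eq_YF} and Proposition \ref{prop_der}(1).

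Evaluation on a transcendence basis of $K(t)$ embeds $V$ in $\wh\Omega^k$. The fields $Y_m$ are Galois over $K(t)$. So $V$ is stable under the decomposition group of $|\cdot|$ in $\Gal(\Omega/K(t))$, and its reduced echelon basis is fixed by that group. By the Ax--Sen--Tate theorem \cite{Ax70}, the fixed field of this group in $\wh\Omega$ is $\wh{K(t)}$. Let $V_0$ be the $\Omega$-span of the echelon basis. It is countable and dense in $V$. Each element of $V_0$ maps $Z$ into $\wh Z$, for every sufficiently large finite extension $Z$ of $K(t)$.

For each $\gamma\in\Gamma$ choose $\delta\in V_0^k$ with $N(\partial_\gamma-\delta)<C^{-1}p^{-C_1J}$. Then choose $Z$ with $\delta(Z)\subset\wh Z^k$, and $m_0$ such that
\begin{equation}\label{eq_close}
\|\partial_\gamma-\delta\|_{ZY_{m+J}}<C^{-1}p^{\lambda(m)},\qquad
\|\partial_\gamma\|_{Z\cdot\gamma(F_{\lambda(m)})}\le Cp^{\lambda(m)}\qquad(m\geq m_0).
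\end{equation}
There are only countably many triples $(\delta,Z,m_0)$. So one of them works for all $\gamma$ in a set $\Sigma\subset\Gamma$ whose closure has Haar measure $\theta>0$.

\step2 Let $m\in\mathcal N$ with $m\geq m_0$, and put $Y:=Y_{m+J}$ and $r:=\dim G_p$. Sequences of elements of $G_p(i_n+\lambda(m))$ act on $Y$ through a subgroup $A\subset\Gal(Y/Y_m)$. Since $i_n\to\infty$, the group $A$ is a quotient of $(\Z/p^{C_1J})^r$. Its fixed field $Y^A$ lies in $F_{\lambda(m)}$. By \eqref{eq_close} and Proposition \ref{prop_der}(2),
\[
\|\delta\|_{Z\cdot\gamma(Y^A)}\le Cp^{\lambda(m)}\quad(\gamma\in\Sigma),\qquad
\|\delta\|_Y\geq C^{-1}p^{\lambda(m)+j}.
\]
Put $A^\circ:=\bigcap_{\gamma\in\Sigma}\gamma A\gamma^{-1}$. Its fixed field is the compositum of the fields $\gamma(Y^A)$. Lemma \ref{lem_der}(1), applied over $Z$ to each component of $\delta$, gives $\|\delta\|_{Y^{A^\circ}}\le Cp^{\lambda(m)+2}$. Lemma \ref{lem_der}(2) then gives
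\[
(\#A^\circ)^2\geq C^{-2}p^{j-2}.
\]

The abelian $p$-group $A^\circ$ is generated by $r$ elements. So if $j$ is large in terms of $Q$, it contains an element $\sigma_m$ of order at least $Q$. As an automorphism of $T_{m+J}$, this element is trivial on $T_m$ and has a cycle of length at least $Q$. Finally, $\gamma^{-1}\sigma_m\gamma\in A$ for all $\gamma$ in a set of measure at least $\theta$. Hence $\sigma_m$ has at most $\#A/\theta\le p^{rC_1J}/\theta$ conjugates under $\Gamma$. This bound is independent of $m$. \qed

\section{Nilpotent and solvable backward orbits}\label{sec_final}

\subsection{Reduction to exceptional maps}

\begin{lemma}\label{lem_nilp}
A thick tree $\cT$ with virtually nilpotent group contains a polycyclic thick tree.
\end{lemma}

\begin{proof}
Let $s$ be a nonzero section of some $L^{\otimes a}$ which vanishes on $H_0$. By Lemma \ref{lem_prune}, we may assume that $s$ has no zero on $\cT$, and that $G:=G_\cT$ is nilpotent of class at most $c$.

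In a transitive action of $G$ on a finite set, an element $\tau$ which acts nontrivially moves a proportion at least $2^{-c}$ of the points. Indeed, taking a commutator at most doubles the size of the support. After fewer than $c$ suitable commutators we reach a nontrivial central permutation, and this has no fixed point.

Discard finitely many places of $K$. At a remaining place $v$, of norm $q_v$, we may assume that the canonical metric comes from a model, that $s$ is integral, and that $f$ is finite \'etale over the locus $s\ne0$ of the model. Suppose that $v$ ramifies in $K(\cT)$. Choose $x\in\cT$ of minimal level which is moved by some $\tau\in I_w$, $w\mid v$. Then $y:=f(x)$ is unramified above $v$. If $\tau$ moves a conjugate $x'$ of $x$, then $s$ vanishes at the reduction of $f(x')$. This happens for a proportion at least $2^{-c}$ of the conjugates of $y$. Computing the height with $s$, we obtain
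\[
a\,\wh h(y)\geq\frac{2^{-c}\log q_v}{[K:\Q]}-C,
\]
with $C$ independent of $v$ and $y$. The height is bounded on $\cT$, so only finitely many places ramify.

The Frattini quotient of $G$ is abelian of finite exponent. By Hermite's theorem it is finite. So $G$ is finitely generated and nilpotent, and has finite rank.
\end{proof}

\begin{proposition}\label{prop_ind}
If $f$ has a polycyclic thick tree $\cT$, then some iterate of $f$ is parabolic. In particular $f$ is exceptional.
\end{proposition}

\begin{proof}
The last assertion follows from Theorem \ref{thm_par}. For the first we use induction on $k$, the case $k=0$ being trivial.

Take $\pi:X'\to X$ and the lift $f'$ of $f^n$ from Lemma \ref{lem_sat}. By Lemma \ref{lem_prune}, we may assume that $\pi$ is \'etale over $\cT$. Above the \'etale locus, $X'$ coincides with the fibre product $X'\times_{X,f^n}X$. So once the root is lifted, every vertex whose level is divisible by $n$ lifts uniquely, and Galois equivariantly. This gives a polycyclic thick tree for $f'$. We may therefore assume that $f$ is saturated.

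Theorem \ref{thm_sym} and Proposition \ref{prop_fib} give a field $F$. Let $q:X\dashrightarrow B$ and $g$ be as in Lemma \ref{lem_chow}, so that $\dim B<k$. We may assume that they are defined over $K$, and that $q$ is regular on $\cT$. By Lemma \ref{lem_count}(1), each fibre of $q$ contains $O(d^{(k-\dim B)l})$ points of $\cT_l$. So $q(\cT)$ is a polycyclic thick tree for $g$. By induction some iterate $g^n$ is parabolic, with function $a_B$.

The graph of $q$ is equidimensional over $B$. So if $P$ is not horizontal, then $\ord_P|_F=m(P)\ord_{q(P)}$ for a prime divisor $q(P)$ of $B$, and $m(P)=1$ for all but finitely many $P$. Put
\[
a(P):=\begin{cases}
m(P)\,a_B(q(P))&\text{if $P$ is not horizontal},\\
1&\text{if $P$ is horizontal and free},\\
0&\text{if $P$ is horizontal and not free}.
\end{cases}
\]
In the first case, the ramification indices satisfy $m(f^nP)\,e_{f^n}(P)=m(P)\,e_{g^n}(q(P))$. In the second, $e_{f^n}(P)=1$ by Proposition \ref{prop_fib}. Each case is preserved by $f$, so $a$ makes $f^n$ parabolic.
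\end{proof}

\subsection{Galois groups of exceptional maps}

Let $f$ be exceptional, with $Y\to A$, $\psi$ and $h$ defined over $K$. Passing to an iterate does not change $K_\infty(f,\alpha)$, so we assume that $l=1$ in Definition \ref{def_exc}. Since $f(X^\circ)=X^\circ$, the set $X\setminus X^\circ$ is totally invariant. Hence $X^\circ$ contains every non-exceptional point and its backward orbit. The map $\psi$ has a fixed point $o$ in the fibre over the origin. We assume that $o$ is rational and that the torus $T$ is split.

\begin{lemma}\label{lem_excgal}
Let $\beta_1,\dots,\beta_s\in Y(K)$, and let $\widetilde G$ be the Galois group of the union of their backward orbits under $\psi$. Then $\widetilde G$ has finite rank. If $A$ is a point or has CM, then $\widetilde G$ is virtually solvable, and each of its virtually nilpotent quotients is virtually abelian.
\end{lemma}

\begin{proof}
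Let $T_A$ and $T_T$ be the products of the $p$-adic Tate modules of $A$ and of $T$, over the primes $p\mid d$. The group $\pi_1^{\text{\'et}}(Y_{\Kb},o)$ is nilpotent. Its part at these primes is a central extension $\pi$ of $T_A$ by $T_T$, and the monodromy of each $\psi^n$ factors through $\pi$. Let $P_i$ be the $\pi$-torsor of paths from $o$ to $\beta_i$. Lifting paths from $o$ gives Galois equivariant surjections $P_i\to\psi^{-n}(\beta_i)$. So $\widetilde G$ is a quotient of the image $\wh G$ of the Galois action on $\pi$ and the $P_i$.

Let $N\subset\wh G$ be the kernel of the action on $T_A\times T_T$. The action of $N$ on $\pi$ is described by a homomorphism to $\operatorname{Hom}(T_A,T_T)$, whose kernel acts on each $P_i$ by translations. So $N$ has a filtration, normal in $\wh G$, whose three graded pieces embed equivariantly in
\[
\operatorname{Hom}(T_A,T_T),\qquad T_A^{\,s},\qquad T_T^{\,s}.
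\]
Hence $\wh G$ has finite rank. In the CM case $\wh G/N$ is virtually abelian, so $\wh G$ is virtually solvable.

Consider a virtually nilpotent quotient of $\wh G$. After enlarging $K$, it is nilpotent, of class $c$ say. Let $\sigma$ be a Frobenius element at a place of good reduction prime to $d$. By Weil's bounds it has no eigenvalue $1$ on the three modules above. So $(\sigma-1)^c$ has finite cokernel on each graded piece of $N$. It also kills the corresponding graded piece of the image of $N$. That image is therefore finite, and the quotient is virtually abelian.
\end{proof}

\begin{lemma}\label{lem_CM}
If the exceptional map $f$ has a polycyclic thick tree $\cT$, then $A$ is a point or has CM.
\end{lemma}

\begin{proof}
We may assume that $\cT\subset X^\circ$. Then $h^{-1}(\cT)$ is a finite union of trees for $\psi$. One of them, say $\cT'$, has positive density, and we take its root to be rational. The group $G_{\cT'}$ has finite rank by Lemma \ref{lem_excgal}. So it is virtually torsion-free, by the first paragraph of the proof of Lemma \ref{lem_lie}. Its subgroup which fixes $h(\cT')$ pointwise has orbits of size at most $\deg h$. This subgroup has finite exponent, and is thus finite. Hence $G_{\cT'}$ is virtually solvable.

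The module $T':=\varprojlim\ker\psi_A^n$ is the direct summand of $T_A$ on which $\psi_A$ is topologically nilpotent. The image of $\cT'$ in $A$ is a thick tree for $\psi_A$. Its ends form a subset of positive measure of a $T'$-torsor, so their differences generate an open subgroup of $T'$. The Galois action on $T'$ therefore factors through $G_{\cT'}$.

This action is semisimple after tensoring with $\Q$, by Faltings \cite{Fal83}. A virtually solvable linear group which acts semisimply in characteristic zero is virtually abelian. So, after enlarging $K$, the Zariski dense set $\bigcup_n\ker\psi_A^n$ is defined over $K^{\rm ab}$. By Zarhin's theorem \cite[Theorem 1]{Zar87}, a $K$-simple abelian variety with infinitely many torsion points over $K^{\rm ab}$ has CM. As in \cite[Proposition 7.8]{JSX26}, we apply this to the simple factors of $A$.
\end{proof}

\subsection{Proof of Theorems \ref{thm_main} and \ref{thm_density}}

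\begin{proof}[Proof of Theorem \ref{thm_density}]
Put $\cT_n:=f^{-n}(\alpha)\cap X(M)$. The sequence $d^{-kn}\#\cT_n$ is non-increasing. If it does not tend to zero, then $\cT$ is a thick tree and $G_\cT$ is a quotient of $\Gal(M/K)$. Using Lemma \ref{lem_nilp} in the nilpotent case, we see that $f$ has a polycyclic thick tree. By Proposition \ref{prop_ind} and Lemma \ref{lem_CM}, $f$ is exceptional with CM.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Suppose that $G_\infty(f,\alpha)$ is virtually nilpotent, or virtually solvable of finite rank. By Lemma \ref{lem_prune}, $\#f^{-n}(\alpha)\gg d^{kn}$. Theorem \ref{thm_density}, with $M=K_\infty(f,\alpha)$, shows that $f$ is exceptional with CM.

Now let $f$ be exceptional with CM. After enlarging $K$, the points $\beta_1,\dots,\beta_s$ of $h^{-1}(\alpha)$ are rational, and $G_\infty(f,\alpha)$ is a quotient of the group $\widetilde G$ of Lemma \ref{lem_excgal}. So it is virtually solvable of finite rank, which completes (1). By the same lemma, it is virtually nilpotent if and only if it is virtually abelian. By Theorem \ref{thm_JSX}, this happens if and only if $\alpha$ is preperiodic, which completes (2).
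\end{proof}

\begin{thebibliography}{DDMS99}

\bibitem[AP20]{AP20} J.~Andrews and C.~Petsche, \emph{Abelian extensions in dynamical Galois theory}, Algebra Number Theory 14 (2020).

\bibitem[Ax70]{Ax70} J.~Ax, \emph{Zeros of polynomials over local fields: the Galois action}, J. Algebra 15 (1970).

\bibitem[BMT22]{BMT22} J.~Bell, R.~Moosa and A.~Topaz, \emph{Invariant hypersurfaces}, J. Inst. Math. Jussieu 21 (2022).

\bibitem[CT09]{CT09} A.~Chambert-Loir and A.~Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier 59 (2009).

\bibitem[DDMS99]{DDMS99} J.~Dixon, M.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem[DY25]{DY25} T.-C.~Dinh and J.~W.~Yap, \emph{Lower bounds for Galois orbits of periodic points for polarized endomorphisms}, arXiv:2512.02343.

\bibitem[Fal83]{Fal83} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

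\bibitem[FOZ24]{FOZ24} A.~Ferraguti, A.~Ostafe and U.~Zannier, \emph{Cyclotomic and abelian points in backward orbits of rational functions}, Adv. Math. 438 (2024).

\bibitem[FP26]{FP26} A.~Ferraguti and C.~Pagano, \emph{$K^{\rm ab}$ has the Bogomolov property for canonical heights}, arXiv:2609.24938.

\bibitem[Fon82]{Fon82} J.-M.~Fontaine, \emph{Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux}, Invent. Math. 65 (1982).

\bibitem[JSX26]{JSX26} Z.~Ji, J.~Song and J.~Xie, \emph{Exceptional maps and abelian points in backward orbits}, arXiv:2609.24701.

\bibitem[LP25]{LP25} C.~Leung and C.~Petsche, \emph{Non-abelian arboreal Galois groups associated to PCF rational maps}, 2025.

\bibitem[Loo24]{Loo24} N.~Looper, \emph{Arakelov--Green's functions for dynamical systems on projective varieties}, arXiv:2404.06981.

\bibitem[MZ18]{MZ18} S.~Meng and D.-Q.~Zhang, \emph{Building blocks of polarized endomorphisms of normal projective varieties}, Adv. Math. 325 (2018).

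\bibitem[MYY24]{MYY24} J.~Moraga, J.~I.~Y\'a\~nez and W.~Yeong, \emph{Polarized endomorphisms of log Calabi--Yau pairs}, arXiv:2406.18092.

\bibitem[Rag72]{Rag72} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem[Ray70]{Ray70} M.~Raynaud, \emph{Faisceaux amples sur les sch\'emas en groupes et les espaces homog\`enes}, Lecture Notes in Math. 119, Springer, 1970.

\bibitem[RR88]{RR88} J.-P.~Rosay and W.~Rudin, \emph{Holomorphic maps from $\C^n$ to $\C^n$}, Trans. Amer. Math. Soc. 310 (1988).

\bibitem[Sen72]{Sen72} S.~Sen, \emph{Ramification in $p$-adic Lie extensions}, Invent. Math. 17 (1972).

\bibitem[Tat64]{Tat64} J.~Tate, \emph{Nilpotent quotient groups}, Topology 3, suppl.~1 (1964).

\bibitem[Ued98]{Ued98} T.~Ueda, \emph{Critical orbits of holomorphic maps on projective spaces}, J. Geom. Anal. 8 (1998).

\bibitem[Yua08]{Yua08} X.~Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

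\bibitem[Zar87]{Zar87} Yu.~G.~Zarhin, \emph{Endomorphisms and torsion of abelian varieties}, Duke Math. J. 54 (1987).

\end{thebibliography}

\end{document}
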